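\documentclass{amsart}
\usepackage{amssymb,amsfonts,hyperref}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\om}{{\omega}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\del}{{\delta}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\gap}{\operatorname{gap}}

\begin{document}

\title[Griffiths singularities for pinning models]{On Griffiths singularities and analyticity of the pressure for pinning models in random environment}
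\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We answer the question whether the quenched free energy of the disordered pinning model is analytic in the localized phase. The answer depends on the law of the charges. For Gaussian charges the free energy is real analytic in the whole localized phase. For charges with two values it is analytic at no point between the critical point of the disordered model and that of the homogeneous model with the smaller value, and it is analytic everywhere else. This holds whenever the probability of the smaller value lies outside a set of zero logarithmic capacity, and for these probabilities it proves the existence of the Griffiths singularity predicted by Kafri and Mukamel. The same conclusion holds for a generic density on a compact interval. We also show that for all integrable charges the free energy is of Gevrey class $2$ in the localized phase. The proofs approximate a random pressure function exponentially well by functions of finitely many charges, and use this to continue the free energy to complex laws of the environment.
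\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

The regularity of the pressure is a basic question about compositions of random positive operators. When the operators contract a cone uniformly, the pressure is analytic in the potential (see \cite{Ru}, \cite{Rugh} and \cite{HK}). Hafouta \cite{Haf} used a random complex Ruelle-Perron-Frobenius (RPF) theorem of this kind to express asymptotic moments through the derivatives of a random pressure function $\Pi_\om(z)$. Two properties of this function are central there. It is holomorphic on a disc which does not depend on $\om$, and it is approximated exponentially well by functions of finitely many coordinates of $\om$. In this paper we study analogous properties for a model in which the contraction is not uniform, because of rare unfavorable stretches of the environment.

In the disordered pinning model a renewal process receives the reward $\om_i+h$ when it visits the site $i$. Here the charges $\om_i$ are independent and identically distributed and $h$ is a real parameter. The model describes polymer adsorption, wetting and DNA denaturation (see \cite{Gi}). Its quenched free energy $F(h)$ vanishes for $h\leq h_c$ and is positive in the localized phase $h>h_c$. Without disorder $F$ is analytic on $(h_c,\infty)$. With disorder, Giacomin and Toninelli \cite{GT} proved that $F$ is infinitely differentiable there. Giacomin and Zamparo \cite{GZ} proved that it is of Gevrey class $3$ when the charges have an exponential moment.

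Griffiths \cite{Gr} discovered for the dilute Ising model that rare regions can destroy analyticity away from the phase transition. Kafri and Mukamel \cite{KM} predicted such a singularity for the pinning model with two-valued charges, at the critical point of the homogeneous model with the smaller charge. Giacomin and Greenblatt \cite{GG} proved that it exists in a reduced model made of independent homogeneous pieces, for the renewal exponent $\alpha=\frac12$. They asked whether the free energy of the pinning model itself is analytic for $h>h_c$, or has further points or regions of non-analyticity; see also the discussion in \cite{GZ}. The difficulty is cancellation. Rare regions produce complex zeros of partition functions near the real axis, but the singularities coming from different regions may disappear in the average over the environment.

We show that both alternatives occur. For Gaussian charges the cancellation is complete and $F$ is analytic on $(h_c,\infty)$. For charges with values $b<a$, and for all probabilities outside a set of zero capacity, the singular set of $F$ is exactly the interval $[h_c,-b]$. Its right endpoint is the predicted singularity. In the reduced model that point is the only singular one, whereas here the whole interval is singular. These results hold for every renewal exponent and every strength of the disorder. Along the way we improve the Gevrey index from $3$ to $2$, assuming only a first moment.

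The two alternatives have a common source. The exponential approximation of the pressure persists in $L^1$ throughout the localized phase, and this makes $F$ holomorphic in the \emph{law} of the charges. Since a Gaussian law can be translated by a complex number, analyticity in $h$ follows. For two-valued charges we use holomorphy in the probability $t$ of the smaller charge. If $F$ were analytic in $h$ for a set of $t$'s of positive capacity, then all its Taylor coefficients at $t=0$ would be analytic on one disc in the $h$-plane. The $m$-th coefficient describes $m$ impurities in a homogeneous system. At the first order $m$ at which a zero enters the disc, all the residues have the same sign, and so they cannot cancel.

Several ingredients are taken from elsewhere. Continuing a Lyapunov exponent to complex probabilities by a telescoping series is due to Peres \cite{Pe}. The estimate that two independent polymers meet with high probability comes from \cite{GT} (see also \cite{GZ}), and we prove a version which is uniform in the law. The propagation of analyticity from a set of positive capacity belongs to the theory of separately analytic functions of Hartogs, Bernstein and Siciak \cite{Si}. P\'erez-Marco \cite{PM} used a similar dichotomy to prove generic divergence in small divisor problems.

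Section \ref{sec2} contains the statements. In Section \ref{LocSec} we prove the exponential approximation of the pressure. Analyticity is proved in Section \ref{AnSec} and the existence of singularities in Section \ref{SingSec}. Some examples are collected in Section \ref{ExSec}.

\section{Preliminaries and main results}\label{sec2}

Throughout the paper we fix an inter-arrival law $K$ of the usual form.

\begin{assumption}\label{KAss}
We have $K(n)=\ell(n)n^{-1-\alpha}$ for $n\geq1$, where $\alpha\geq0$, the function $\ell$ is positive and slowly varying, and $\sum_{n}K(n)=1$.
\end{assumption}

The normalization is harmless, since multiplying $K$ by a constant amounts to translating $h$. By the Potter bounds (see \cite{BGT}, Theorem 1.5.6) there are $\kappa\in(0,1)$ and $\gamma>0$ so that for all positive integers $m\leq n+1$,
\begin{equation}\label{K}
K(m)\geq\kappa K(n)\quad\text{and}\quad K(m)\geq\kappa m^{-\gamma}.
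\end{equation}

For integers $i<j$, a \emph{configuration from $i$ to $j$} is a set of integers $\tau=\{i=t_0<t_1<\dots<t_k=j\}$. Given a sequence of charges $x=(x_l)$, we define its weight and the partition function by
\[
w_x(\tau)=\prod_{l=1}^kK(t_l-t_{l-1})\prod_{l=1}^{k-1}e^{x_{t_l}},\qquad Z_{i,j}(x)=\sum_\tau w_x(\tau).
\]
Thus $Z_{i,j}$ depends only on $x_{i+1},\dots,x_{j-1}$. For real $x$ let $P^x_{i,j}(\tau)=w_x(\tau)/Z_{i,j}(x)$ be the Gibbs measure. For $z\in\bbC$ we write $x+z$ for the sequence $(x_l+z)$.

Let $\cP$ be the set of probability measures on $\bbR$ with a finite first moment. If the $\om_l$ are independent with law $\mu\in\cP$, then by Kingman's theorem the limit
\[
F(\mu,h)=\lim_{n\to\infty}\frac1n\ln Z_{0,n}(\om+h)
\]
exists almost surely and in $L^1$, and it is a nonnegative constant (see \cite{Gi}, Ch.~4). Put $F(\mu)=F(\mu,0)$. Then $F(\mu,h)=F(\mu^h)$, where $\mu^h$ is the translate of $\mu$ by $h$. For a point mass we have $F(\del_y)=0$ if $y\leq 0$, while for $y>0$ the number $f=F(\del_y)$ is the positive solution of
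\begin{equation}\label{Pure}
\sum_{n\geq1}K(n)e^{-nf}=e^{-y}
\end{equation}
(see \cite{Gi}, Ch.~2). Set
\begin{gather*}
h_c(\mu)=\inf\{h:F(\mu,h)>0\},\\
\Sing(\mu)=\{h\in\bbR:F(\mu,\cdot)\text{ is not real analytic at }h\}.
\end{gather*}
The function $\ln Z_{0,n}$ is convex and its partial derivatives lie in $[0,1]$. Hence $F$ is nondecreasing for the stochastic order and $1$-Lipschitz for the Wasserstein distance $W_1$, and by Jensen's inequality $h_c(\mu)\leq-\int x\,d\mu(x)$. In particular,
\begin{equation}\label{hc}
-a\leq h_c(\mu)<-b\quad\text{if }\mu([b,a])=1\text{ and }\mu\neq\del_b.
\end{equation}

Let $\cM$ be the Banach space of complex Borel measures $\nu$ on $\bbR$ with the norm $\int(1+|x|)\,d|\nu|(x)<\infty$. We reserve the notation $\|\nu\|$ for the total variation $|\nu|(\bbR)$. We begin with the regularity statements.

\begin{theorem}\label{AnThm}
Let $\mu\in\cP$.

(i) For any compact interval $I\subset(h_c(\mu),\infty)$ there is a constant $C$ so that
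\[
|\partial_h^kF(\mu,h)|\leq C^{k}(k!)^2\quad\text{for all }k\geq1\text{ and }h\in I.
\]

(ii) If $F(\mu)>0$, then there is a holomorphic function on a ball around $\mu$ in $\cM$ which coincides with $F$ at all the probability measures in that ball.

(iii) The function $(\beta,h)\to F(\mu*N(0,\beta^2),h)$ is real analytic at every point where it is positive and $\beta>0$. In particular, for Gaussian charges the free energy is real analytic in the whole localized phase.

(iv) If $\mu([b,\infty))=1$, then $F(\mu,\cdot)$ is real analytic on $(-b,\infty)$.
\end{theorem}

Recall that a Borel subset of $\bbC$ is \emph{polar} if its logarithmic capacity is zero. Countable unions of such sets are polar, and so is the set $\{v=-\infty\}$ for any subharmonic function $v\not\equiv-\infty$ on a domain (see \cite{Ra}, Ch.~3). By Frostman's lemma polar sets have Hausdorff dimension zero.

\begin{theorem}\label{SingThm}
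Let $b<a$. The equality
\begin{equation}\label{Main}
\Sing(\mu)=[h_c(\mu),-b]
\end{equation}
holds in each of the following cases.

(i) $\mu=(1-t)\del_a+t\del_b$, for every $t\in(0,1)$ outside a polar set.

(ii) $\mu=p\del_a+q\del_b+(1-p-q)\rho$, where $\rho$ is any given probability measure on $[b,a]$, for Lebesgue almost every pair $p,q>0$ with $p+q<1$.

(iii) $\mu$ has a density belonging to a certain residual subset of the space of probability densities on $[b,a]$, equipped with the $L^1$ metric.
\end{theorem}

By (\ref{hc}) the interval in (\ref{Main}) has positive length.

\begin{remark}
We do not know whether the exceptional set in (i), which may depend on $K$, $a$ and $b$, is empty. Thus Theorem \ref{SingThm} does not decide the case of one prescribed probability, such as $t=\frac12$. We also do not claim that the index $2$ in Theorem \ref{AnThm} (i) is optimal.
\end{remark}

\section{Exponential approximation of the random pressure}\label{LocSec}

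Put $Z_{i,i}=1$. For real $x$ define $\varphi_{i,i+1}=\ln K(1)$ and
\[
\varphi_{i,j}=\ln\frac{Z_{i,j}\,Z_{i+1,j-1}}{Z_{i,j-1}\,Z_{i+1,j}},\qquad j-i\geq2,
\]
and write $\varphi_n=\varphi_{0,n}$. Induction on $j-i$ gives
\begin{equation}\label{Tele}
\ln Z_{i,j}=\sum_{i\leq k<l\leq j}\varphi_{k,l}.
\end{equation}
The role of the random pressure of \cite{Haf} is played by
\[
\Pi_\om(h)=\lim_{n\to\infty}\ln\frac{Z_{-n,0}(\om+h)}{Z_{-n,-1}(\om+h)}=\sum_{n\geq1}\varphi_{-n,0}(\om+h).
\]
The $n$-th term depends on $n-1$ charges. We will show that in the localized phase it is exponentially small in $L^1$.

For $n\geq3$ let $q_n(x)$ be the probability that two independent configurations with laws $P^x_{0,n}$ and $P^x_{1,n-1}$ have no common point in $[2,n-2]$. Let $q_n'(x)$ be the same probability for $P^x_{0,n-1}$ and $P^x_{1,n}$. Set
\[
Q_n=q_n+q_n'\quad\text{and}\quad\Delta_n=Z_{0,n}Z_{1,n-1}-Z_{0,n-1}Z_{1,n}.
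\]

\begin{lemma}\label{CrossLem}
There is a constant $C_0$, depending only on $K$, so that the following holds for all real $x$ and $n\geq3$.

(i) For any $z\in\bbC$,
\[
|\Delta_n(x+z)|\leq C_0e^{2n|z|}Q_n(x)Z_{0,n-1}(x)Z_{1,n}(x).
\]

(ii) The function $z\to\varphi_n(x+z)$ extends holomorphically to the disc $|z|\leq\frac1{10n}$, and $|\varphi_n(x+z)|\leq C_0Q_n(x)$ there.
\end{lemma}

\begin{proof}
Let $j\geq2$. The configurations from $0$ to $j$ which contain $1$ have total weight $K(1)e^{x_1}Z_{1,j}$. The other ones are obtained from the configurations from $1$ to $j$ by lengthening the first gap by one. Hence by (\ref{K}),
\[
Z_{0,j}/Z_{1,j}-K(1)e^{x_1}\in[\kappa,\kappa^{-1}].
\]
Taking $j=n$ and $j=n-1$ we get
\begin{equation}\label{Bdd}
\kappa^2\leq e^{\varphi_n(x)}\leq\kappa^{-2}.
\end{equation}

Expand the two products in $\Delta_n$ as sums over pairs of configurations. If a pair has a common point in $[2,n-2]$, exchange the parts lying to the right of the first such point. This is a weight preserving bijection between the pairs of this type in the two products, also for complex charges. So only the pairs without such a point contribute to $\Delta_n$. Replacing $x$ by $x+z$ multiplies the weight of a pair by a factor of modulus at most $e^{2n|z|}$, and therefore
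\[
|\Delta_n(x+z)|\leq e^{2n|z|}\big(q_nZ_{0,n}Z_{1,n-1}+q_n'Z_{0,n-1}Z_{1,n}\big)(x).
\]
Together with (\ref{Bdd}) this proves (i).

Next, when $j-i\leq n$ the ratio $Z_{i,j}(x+z)/Z_{i,j}(x)$ is an average of numbers $e^{kz}$ with $0\leq k\leq n$. Thus
\begin{equation}\label{Small}
\Big|\frac{Z_{i,j}(x+z)}{Z_{i,j}(x)}-1\Big|\leq e^{n|z|}-1.
\end{equation}
For $|z|\leq\frac1{10n}$ the right hand side is less than $\frac19$, and so the principal logarithm of the ratio has modulus at most $\frac18$. This gives the extension in (ii). By (\ref{Bdd}) its values lie in the rectangle $|\Re\zeta|\leq2|\ln\kappa|+\frac12$, $|\Im\zeta|\leq\frac12$, on which $|\zeta|\leq C|e^\zeta-1|$. Since $e^{\varphi_n}-1=\Delta_n/(Z_{0,n-1}Z_{1,n})$, the bound in (ii) follows from (i) and (\ref{Small}).
\end{proof}

We now estimate $Q_n$ in a fixed environment. Let $f>0$ and let $L\geq2$ be an integer such that
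\begin{equation}\label{L}
\kappa^{-2}(10L)^\gamma e^{-fL}\leq2^{-10}.
\end{equation}
We call a block $\{u,\dots,v\}$ of $L$ consecutive integers \emph{good} if
\[
x_u>-L\quad\text{and}\quad x_u+x_v+\ln Z_{u,v}(x)>fL.
\]
This is an open condition on the $L$ charges of the block. For each $n\geq 3$ fix $N=[\frac{n-3}L]$ disjoint blocks of length $L$ inside $[2,n-2]$.

\begin{lemma}\label{MeetLem}
There are $C,c>0$, depending only on $K$ and $L$, so that $Q_n(x)\leq Ce^{-cn}$ whenever at least $0.9N$ of these blocks are good.
\end{lemma}

\begin{proof}
We may assume that $n\geq2L+4$, so that $n\leq2NL$. Let $i\in\{0,1\}$ and $j\in\{n-1,n\}$. We first show that under $P_{i,j}^x$ few good blocks are missed.

Let $\mathcal B$ be a collection of $s\geq N/5$ good blocks and let $\tau$ be a configuration from $i$ to $j$ which avoids all of them. Going from left to right, add to $\tau$ a configuration $\sigma$ from $u$ to $v$ in each block $\{u,\dots,v\}\in\mathcal B$. If $(r,r')$ is the current gap containing the block, then by (\ref{K}) the weight is multiplied by
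\[
\frac{K(u-r)K(r'-v)}{K(r'-r)}\,e^{x_u+x_v}w_x(\sigma)\geq\kappa^2(u-r)^{-\gamma}e^{x_u+x_v}w_x(\sigma).
\]
The $s$ intervals $(r,u)$ are disjoint, so the product of their lengths is at most $(n/s)^s\leq(10L)^s$. The final configuration determines $\tau$ and all the $\sigma$'s. Summing over these and using (\ref{L}), we obtain
\[
P^x_{i,j}(\tau\text{ avoids all the blocks of }\mathcal B)\leq\big(\kappa^{-2}(10L)^\gamma e^{-fL}\big)^s\leq4^{-N}.
\]
There are at most $2^N$ collections $\mathcal B$. So the probability of missing at least $N/5$ good blocks is at most $2^{-N}$.

Next, let $u$ be the left endpoint of a good block visited by $\tau$. Condition on the collection of visited good blocks and on $\tau\setminus\{u\}$. If $\tau\setminus\{u\}$ does not meet the block, then $u\in\tau$. Otherwise let $(r,r')$ be the gap of $\tau\setminus\{u\}$ which contains $u$. Then $r'-u<L$, and the conditional odds of the event $u\in\tau$ are
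\[
e^{x_u}\frac{K(u-r)K(r'-u)}{K(r'-r)}\geq e^{-L}\kappa^2L^{-\gamma}.
\]
In both cases the conditional probability that $u\in\tau$ is at least some $\del=\del(K,L)>0$.

Finally, take two independent configurations as in the definition of $q_n$ or $q_n'$. Outside an event of probability $2^{1-N}$ there are at least $N/2$ good blocks visited by both. Condition on the two collections of visited good blocks, and inspect the left endpoints of the common blocks one after another. Each of them belongs to both configurations with conditional probability at least $\del^2$. Hence $q_n$ and $q_n'$ do not exceed $2^{1-N}+(1-\del^2)^{N/2}$.
\end{proof}

For $\nu\in\cM$ put
\[
p_n(\nu)=\int\varphi_n\,d\nu^{\otimes(n-1)},\qquad n\geq1.
\]
The function $\varphi_2=\ln(e^{x_1}+K(2)/K(1)^2)$ grows at most linearly and all the other $\varphi_n$'s are bounded. So each $p_n$ is a continuous polynomial on $\cM$. When $\nu(\bbR)=1$, it follows from (\ref{Tele}) that
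\begin{equation}\label{Cesaro}
\frac1n\int\ln Z_{0,n}\,d\nu^{\otimes(n-1)}=\sum_{k=1}^n\frac{n-k+1}n\,p_k(\nu).
\end{equation}

\begin{proposition}\label{LocProp}
Let $\cK\subset\cP$ be a weakly compact set on which $F>0$. Then there are $\ve,c,C>0$ so that for any $\nu\in\cM$ with $\inf_{\mu\in\cK}\|\nu-\mu\|<\ve$ and any $n\geq3$,
\begin{equation}\label{ExpApp}
|p_n(\nu)|\leq C_0\int Q_n\,d|\nu|^{\otimes(n-1)}\leq Ce^{-cn}.
\end{equation}
If such a $\nu$ is a probability measure, then $F(\nu)=\sum_{n\geq1}p_n(\nu)$.
\end{proposition}

\begin{proof}
Let $\mu\in\cK$ and $f=F(\mu)/2$. By the definition of $F$, the $\mu^{\otimes L}$-probability that a block is good tends to $1$ as $L\to\infty$. Fix $L$ which satisfies (\ref{L}) and for which this probability is larger than $0.96$. Goodness is an open condition, so the same inequality holds on a weak neighborhood of $\mu$. By compactness, finitely many pairs $(f,L)$ serve all $\mu\in\cK$.

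Suppose that $\|\nu-\mu\|<\ve$ with $\mu\in\cK$, and put $\bar\nu=|\nu|/\|\nu\|$. Then $\|\bar\nu-\mu\|<2\ve$. If $\ve$ is small, then for the pair $(f,L)$ serving $\mu$ a block is good with $\bar\nu^{\otimes L}$-probability at least $0.95$. Different blocks are independent, so Hoeffding's inequality and Lemma \ref{MeetLem} give
\[
\int Q_n\,d\bar\nu^{\otimes(n-1)}\leq C'e^{-c'n},
\]
where $C',c'>0$ do not depend on $\nu$ or on $\ve$. Passing from $\bar\nu$ to $|\nu|$ costs at most a factor $(1+\ve)^n$. Taking $\ve<c'/2$ we obtain the second inequality in (\ref{ExpApp}). The first one is Lemma \ref{CrossLem} (ii) with $z=0$. The last assertion follows by letting $n\to\infty$ in (\ref{Cesaro}).
\end{proof}

\section{Analyticity: Proof of Theorem \ref{AnThm}}\label{AnSec}

\subsection{The Gevrey bound}
Apply Proposition \ref{LocProp} with $\cK=\{\mu^h:h\in I\}$. Then $F(\mu,h)=\sum_n\bbE\varphi_n(\om+h)$ on $I$. By Lemma \ref{CrossLem} (ii) and the Cauchy estimates, for $n\geq3$ we may differentiate under the expectation and
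\[
\big|\partial_h^k\,\bbE\varphi_n(\om+h)\big|\leq C_0k!(10n)^k\,\bbE Q_n(\om+h)\leq Ck!(10n)^ke^{-cn}.
\]
The term $n=1$ is constant. By (\ref{Small}) the $k$-th derivative of the term $n=2$ is at most $20^kk!$ in modulus when $k\geq1$. Since $n^ke^{-cn}\leq k!(2/c)^ke^{-cn/2}$, the series can be differentiated term by term and (i) follows.

\subsection{Complex laws and Gaussian charges}
Apply Proposition \ref{LocProp} with $\cK=\{\mu\}$. The series $\sum_np_n(\nu)$ of continuous polynomials converges uniformly on a ball around $\mu$ in $\cM$. Its sum is therefore holomorphic, which proves (ii).

For $h\in\bbC$ and $\beta\neq0$ with $|\arg\beta|<\frac\pi4$ consider the complex measure
\[
d\nu_{\beta,h}(x)=\frac1{\sqrt{2\pi}\,\beta}\,e^{-\frac{(x-h)^2}{2\beta^2}}dx.
\]
Its density is holomorphic in $(\beta,h)$ and, locally uniformly in $(\beta,h)$, is dominated by a function of the form $Ce^{-cx^2}$. Hence $(\beta,h)\to\nu_{\beta,h}$ is holomorphic with values in $\cM$. Convolution with $\mu$ is a bounded operator on $\cM$, since $1+|x+y|\leq(1+|x|)(1+|y|)$. For real parameters we have $F(\mu*N(0,\beta^2),h)=F(\mu*\nu_{\beta,h})$, and so (iii) follows from (ii).

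\subsection{The uniformly localized region}
Here we show that for $h>-b$ the random pressure is holomorphic on a deterministic disc, as it is under the complex RPF theorem. Fix $y=b+h>0$ and consider sequences $x$ with $x_l\geq y$ for all $l$. Take $f=F(\del_y)/2$. Since $Z_{u,v}$ is monotone in the charges, for a sufficiently large $L$ every block is good. By Lemmas \ref{CrossLem} and \ref{MeetLem} there are $C_1,c>0$ so that for all such $x$ and $n\geq3$,
\begin{equation}\label{UnifD}
|\Delta_n(x+z)|\leq C_1e^{(2|z|-c)n}Z_{0,n-1}(x)Z_{1,n}(x).
\end{equation}
Choose $n_0\geq3$ so that $C_1e^{-cn_0/2}\leq\frac12$ and $\sum_{n>n_0}4C_1e^{-cn/2}\leq\frac c{16}$. Put $\ve_n=\frac c{16n_0}$ for $n\leq n_0$ and $\ve_n=4C_1e^{-cn/2}$ for $n>n_0$. Then $\sum_n\ve_n\leq\frac c8$.

We claim that there is $r\in(0,\frac c8)$ so that for all $n$ and all $x$ as above, $Z_{0,n}(x+z)$ has no zeros in the disc $|z|<r$ and the holomorphic continuation of $\varphi_n$ satisfies
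\begin{equation}\label{Ind}
|\varphi_n(x+z)-\varphi_n(x)|\leq\ve_n,\qquad|z|<r.
\end{equation}
By (\ref{Small}) we can choose $r$ so that this holds for $n\leq n_0$. Let $n>n_0$ and assume the claim for all smaller lengths. Our class of sequences is invariant under shifts, so by (\ref{Tele}) every proper subinterval $[i,j]$ of $[0,n]$ satisfies
\[
|Z_{i,j}(x+z)|\geq e^{-cn/8}Z_{i,j}(x).
\]
Combining this with (\ref{UnifD}) we get
\[
\Big|\frac{Z_{0,n}Z_{1,n-1}}{Z_{0,n-1}Z_{1,n}}(x+z)-1\Big|\leq C_1e^{(2r+c/4-c)n}\leq C_1e^{-cn/2}\leq\frac12.
\]
Hence $Z_{0,n}(x+z)\neq0$, and $\varphi_n(x+z)$ is the principal logarithm of the ratio above. Its modulus is at most $2C_1e^{-cn/2}$ on the whole disc, which gives (\ref{Ind}) and proves the claim.

By Proposition \ref{LocProp}, for small real $z$ we have
\[
F(\mu,h+z)-F(\mu,h)=\sum_{n\geq1}\bbE\big[\varphi_n(\om+h+z)-\varphi_n(\om+h)\big].
\]
By (\ref{Ind}) the right hand side is holomorphic for $|z|<r$. This proves (iv). \qed

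\section{Griffiths singularities: Proof of Theorem \ref{SingThm}}\label{SingSec}

Fix $b<a$. Let $I\subset(-a,-b)$ be a compact interval with distinct rational endpoints and let $M\in\bbN$. Denote by $\cC(I,M)$ the set of probability measures $\mu$ on $[b,a]$ with the following two properties:
\begin{itemize}
\item $F(\mu,\min I)\geq1/M$;
\item the restriction of $F(\mu,\cdot)$ to $I$ extends to a holomorphic function, bounded by $M$, on the open $1/M$-neighborhood of $I$ in $\bbC$.
\end{itemize}
The free energy is weakly continuous on laws supported in $[b,a]$, so by Montel's theorem $\cC(I,M)$ is weakly closed.

Let $\mu\neq\del_b$ be a law on $[b,a]$ which belongs to none of these countably many sets. By (\ref{hc}) the closed set $\Sing(\mu)$ contains the nonempty interval $(h_c(\mu),-b)$. On the other hand, $F(\mu,\cdot)$ vanishes to the left of $h_c(\mu)$, and it is analytic to the right of $-b$ by Theorem \ref{AnThm} (iv). So $\mu$ satisfies (\ref{Main}), and our task is to show that each $\cC(I,M)$ is small.

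\subsection{Propagation of analyticity to the homogeneous model}
Let $\rho$ be a probability measure on $[b,a]$. For $t\in\bbC$ and $h\in\bbR$ put
\[
\mu_t=(1-t)\del_a+t\rho,\qquad A_n(t,h)=\int\ln Z_{0,n}(x+h)\,d\mu_t^{\otimes(n-1)}(x).
\]
Then $A_n$ is a polynomial in $t$. If $h>-a$, then by (\ref{Cesaro}) and Proposition \ref{LocProp} with $\cK=\{\del_{a+h}\}$, the polynomials $A_n(\cdot,h)/n$ converge uniformly near $t=0$ to
\begin{equation}\label{G}
G(t,h)=\sum_{n\geq1}p_n(\mu_t^h).
\end{equation}
Let $g_m(\rho,h)$ be the $m$-th Taylor coefficient of $G(\cdot,h)$ at $0$. It is the limit of the coefficient of $t^m$ in $A_n(t,h)/n$.

\begin{lemma}\label{PropLem}
Suppose that the set $E=\{t\in[0,1]:\mu_t\in\cC(I,M)\}$ is not polar. Then there is a complex neighborhood of $I$, independent of $m$, to which all the functions $g_m(\rho,\cdot)|_I$ extend holomorphically.
\end{lemma}

\begin{proof}
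The set $E$ is compact. Let $t_1=\max E$. By monotonicity $F\geq1/M$ on the weakly compact set $\cK=\{\mu_t^h:0\leq t\leq t_1,\ h\in I\}$. Since $\|\mu_t^h-\mu_{t'}^h\|\leq2|t-t'|$, Proposition \ref{LocProp} provides a bounded domain $U\supset[0,t_1]$ so that the series (\ref{G}) converges uniformly on $U\times I$. Thus $G$ is bounded and continuous on $U\times I$ and holomorphic in $t$, and $G(t,h)=F(\mu_t,h)$ for $t\in[0,t_1]$.

Rescale $I$ to $[-1,1]$ and divide $G$ by a constant so that $|G|\leq1$. Consider the Chebyshev coefficients
\[
c_k(t)=\frac1\pi\int_0^\pi G(t,\cos\vartheta)\cos(k\vartheta)\,d\vartheta,\qquad k\geq1.
\]
We use Bernstein's theorem (see \cite{Tr}, Ch.~8). A function which is holomorphic near $[-1,1]$ has exponentially decaying Chebyshev coefficients. Conversely, a continuous function whose coefficients are $O(e^{-\del k})$ extends holomorphically to the interior of the ellipse with foci $\pm1$ whose semi-axes have sum $e^\del$.

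The functions $v_k=\frac1k\ln|c_k|$ are subharmonic and nonpositive on $U$, and by Bernstein's theorem $\limsup_kv_k(t)<0$ for every $t\in E$. Choose $r>0$ so that $U$ contains the closed disc of radius $3r$ around $0$. We claim that
\begin{equation}\label{Hartogs}
\limsup_{k\to\infty}\max_{|t|\leq r}v_k(t)<0.
\end{equation}
Otherwise there are $k_1<k_2<\dots$ and points $z_j$ with $|z_j|\leq r$ and $v_{k_j}(z_j)\geq-2^{-j}$. By nonpositivity and the sub-mean inequality,
\[
\int_{|t|<r}v_{k_j}\geq\int_{|t-z_j|<2r}v_{k_j}\geq-4\pi r^22^{-j},
\]
where the integrals are taken with respect to area. The function $v=\sum_jv_{k_j}$ is a decreasing limit of subharmonic functions and is integrable on the disc $|t|<r$. So it is subharmonic on $U$ and not identically $-\infty$. But $v=-\infty$ on $E$, which is impossible because $E$ is not polar.

By (\ref{Hartogs}) there is $\del>0$ so that $|c_k(t)|\leq e^{-\del k}$ for $|t|\leq r$ and all large $k$. By the Cauchy formula the $k$-th Chebyshev coefficient of $g_m(\rho,\cdot)$ is $O(r^{-m}e^{-\del k})$. Hence all these functions extend to the same ellipse.
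\end{proof}

The next proposition says that the conclusion of Lemma \ref{PropLem} is false when $\rho=\del_b$. Its proof occupies the following three subsections, in which $\mu_t=(1-t)\del_a+t\del_b$ and $g_m=g_m(\del_b,\cdot)$.

\begin{proposition}\label{NoDisc}
Let $V$ be an open disc centered at a real point $h_0$, with $V\cap\bbR\subset(-a,-b)$. Then for some $m$ the restriction of $g_m$ to $V\cap\bbR$ has no holomorphic extension to $V$.
\end{proposition}

\subsection{Finitely many impurities}
By (\ref{Pure}) and the implicit function theorem, the function $f(h)=F(\del_{a+h})$ extends holomorphically to a neighborhood of $h_0$, with positive real part. Put
\[
K_h(n)=K(n)e^{a+h-nf(h)},\qquad R_h(s)=\frac{1-\sum_nK_h(n)s^n}{1-s}.
\]
Since $\sum_nK_h(n)=1$, the function $R_h(s)$ is jointly holomorphic near $\{h_0\}\times\{|s|\leq1\}$. It has no zeros on this set, because $K_{h_0}$ is a probability law with $K_{h_0}(1)>0$ and $R_{h_0}(1)$ is its mean. It suffices to prove the proposition for small discs. So we assume from now on that $1/R_h(s)$ is holomorphic and bounded on $V\times\{|s|<e^{2c}\}$ for some $c>0$. Define $u_h(n)$ and $u_h(\infty)$ by
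\[
\sum_{n\geq0}u_h(n)s^n=\frac1{(1-s)R_h(s)},\qquad u_h(\infty)=\frac1{R_h(1)}.
\]
These are bounded holomorphic functions of $h\in V$. Subtracting the pole at $s=1$ and using the Cauchy estimates, we get
\begin{equation}\label{Renewal}
|u_h(n)-u_h(\infty)|\leq Ce^{-cn},\qquad h\in V.
\end{equation}

For real $h$ let $E_h$ be the expectation for the stationary renewal process on $\bbZ$ with inter-arrival law $K_h$, and let $\eta_i$ be the indicator of a renewal at $i$. For $i_1<\dots<i_k$ we have
\begin{equation}\label{Moments}
E_h[\eta_{i_1}\cdots\eta_{i_k}]=u_h(\infty)\prod_{l=1}^{k-1}u_h(i_{l+1}-i_l).
\end{equation}
For complex $h\in V$ we use (\ref{Moments}) and $E_h1=1$ to define $E_h$ on linear combinations of such products. Let $\theta=1-e^{b-a}\in(0,1)$. For a finite set $T\subset\bbZ$ put
\[
\chi_T=\prod_{i\in T}(1-\theta\eta_i),\qquad Y_T(h)=E_h\chi_T.
\]
The function $Y_T$ is holomorphic on $V$, does not change when $T$ is translated, and satisfies
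\begin{equation}\label{YBound}
|Y_T(h)|\leq C^{|T|}\ \text{ on }V,\qquad Y_T(h)\geq(1-\theta)^{|T|}\ \text{ on }V\cap\bbR.
\end{equation}

For a finite set $S$ with $|S|=m\geq2$, let $\gap(S)$ be the largest distance between consecutive points of $S$. Split $S$ at such a gap into a left part $S_1$ and a right part $S_2$, and for $T\subset S$ write $T_i=T\cap S_i$. For a singleton put $\gap(S)=0$. Expanding $\chi_T$ and using (\ref{Renewal}) and (\ref{Moments}), we obtain
\begin{equation}\label{Factor}
|Y_T(h)-Y_{T_1}(h)Y_{T_2}(h)|\leq C_me^{-c\gap(S)},\qquad h\in V.
\end{equation}

Let $\cS_m$ be the family of sets $S\subset\bbZ$ with $|S|=m$ and $\min S=0$. For $g\geq1$ it contains at most $g^{m-1}$ sets with $\gap(S)=g$. Let $x^T$ be the sequence equal to $b$ on $T$ and to $a$ elsewhere.

\begin{lemma}\label{CoefLem}
For any $m\geq1$ and $h\in V\cap\bbR$,
\[
g_m(h)=\sum_{S\in\cS_m}W_S(h),\quad\text{where}\quad W_S(h)=\sum_{T\subset S}(-1)^{|S\setminus T|}\ln Y_T(h),
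\]
and the series converges absolutely.
\end{lemma}

\begin{proof}
When all the charges equal $a+h$, the Gibbs measure $P_{0,n}$ is the law of the renewal process on $[0,n]$ conditioned on $\eta_0=\eta_n=1$. Hence for $T\subset[1,n-1]$,
\[
\frac{Z_{0,n}(x^T+h)}{Z_{0,n}(x^\emptyset+h)}=\frac{E_h[\eta_0\chi_T\eta_n]}{E_h[\eta_0\eta_n]}.
\]
Expand the powers of $1-t$ in
\[
A_n(t,h)=\sum_{T\subset[1,n-1]}t^{|T|}(1-t)^{n-1-|T|}\ln Z_{0,n}(x^T+h).
\]
An alternating sum over the subsets of a nonempty set annihilates constants. So the coefficient of $t^m$ equals
\[
\sum_{S\subset[1,n-1],\,|S|=m}W_S^n,\quad\text{where}\quad W_S^n=\sum_{T\subset S}(-1)^{|S\setminus T|}\ln E_h[\eta_0\chi_T\eta_n].
\]

If $m\geq2$, then as in (\ref{Factor}),
\[
E_h[\eta_0\chi_T\eta_n]=E_h[\eta_0\chi_{T_1}]\,E_h[\chi_{T_2}\eta_n]+O(e^{-c\gap(S)}).
\]
All three expectations lie between $(1-\theta)^mu_h(\infty)\inf_ku_h(k)>0$ and $1$. The alternating sum also annihilates functions of $T_1$ alone and functions of $T_2$ alone. Therefore $|W_S^n|\leq C e^{-c\gap(S)}$, with $C$ independent of $n$ and $S$. This bound is clear for $m=1$ too.

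By (\ref{Renewal}) and (\ref{Moments}), for a fixed $T$ we have $E_h[\eta_0\chi_{T+k}\eta_n]\to u_h(\infty)^2Y_T(h)$ as $k$ and $n-k$ tend to infinity. Hence $W^n_{S+k}\to W_S(h)$ for each $S\in\cS_m$. Group the sets into translation classes and divide by $n$. The lemma then follows by dominated convergence.
\end{proof}

\subsection{Existence of zeros}

\begin{lemma}\label{ZeroLem}
There is a finite set $T$ so that $Y_T$ has a zero in $V$.
\end{lemma}

\begin{proof}
We first find $t\in[0,1]$ with $h_c(\mu_t)=h_0$. Put $D=e^{a-b}-1$. Fix all the charges except the one at $i$, and let $\pi_i$ be the Gibbs probability that $i\in\tau$ when this charge is $b+h$. Raising it to $a+h$ increases $\ln Z_{0,n}$ by $\ln(1+D\pi_i)\leq D\pi_i$, and it also increases the probability that $i\in\tau$. Summing over $i$ and averaging, we get for $t\in[0,1]$ and all real $h$,
\[
0\leq-\partial_tA_n(t,h)\leq D\,\partial_hA_n(t,h).
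\]
Hence $F(\mu_{t+s},h)\leq F(\mu_t,h)\leq F(\mu_{t+s},h+Ds)$ when $0\leq t\leq t+s\leq1$, and so $t\to h_c(\mu_t)$ is continuous. Since $h_c(\mu_0)=-a$ and $h_c(\mu_1)=-b$, the required $t$ exists.

Next, let $h\in V\cap\bbR$ and $T\subset[1,n-1]$. Decomposing according to the last renewal $r\leq0$ and the first renewal $r'\geq n$ gives
\[
Y_T(h)=u_h(\infty)e^{a+h}\sum_{r\leq0,\ r'\geq n}e^{-(r'-r)f(h)}\sum_{\sigma\subset[1,n-1]}w_{x^T+h}(\{r,r'\}\cup\sigma).
\]
The inner sum equals $Z_{0,n}(x^T+h)$ when $r=0$ and $r'=n$. By (\ref{K}) it is always at most $\kappa^{-2}Z_{0,n}(x^T+h)$. Since $f(h)>0$, we conclude that
\begin{equation}\label{Compare}
\ln Y_T(h)=\ln Z_{0,n}(x^T+h)-nf(h)+O(1)
\end{equation}
uniformly in $n$ and $T$.

Suppose that no $Y_T$ vanishes in $V$. Then each $\ln Y_T$ extends holomorphically to $V$, and so does
\[
H_n(h)=\frac1n\sum_{T\subset[1,n-1]}t^{|T|}(1-t)^{n-1-|T|}\ln Y_T(h).
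\]
By (\ref{YBound}) the functions $e^{H_n}$ are uniformly bounded on $V$. By (\ref{Compare}) they converge on $V\cap\bbR$ to $e^{F(\mu_t,h)-f(h)}$. Montel's theorem now shows that $F(\mu_t,\cdot)$ is real analytic on $V\cap\bbR$. This is impossible, since it vanishes to the left of $h_0$ and is positive to the right of $h_0$.
\end{proof}

\subsection{Absence of cancellation: proof of Proposition \ref{NoDisc}}
By Lemma \ref{ZeroLem} there is a smallest $m\geq1$ such that $Y_{S_*}(\zeta)=0$ for some $S_*\in\cS_m$ and $\zeta\in V$. Let $V'$ be a smaller open disc centered at $h_0$ which contains $\zeta$. We claim that
\begin{equation}\label{Lower}
\inf\{|Y_T(h)|:\ |T|<m,\ h\in V'\}>0.
\end{equation}
This follows by induction on $|T|$. For sets with a sufficiently large gap, use (\ref{Factor}) with $S=T$ and the induction hypothesis. Up to translation only finitely many sets of the given size remain. By the minimality of $m$, the corresponding functions have no zeros in $V$, which contains the closure of $V'$.

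By (\ref{Factor}) and (\ref{Lower}) there is $g_*>\gap(S_*)$ so that for any $S\in\cS_m$ with $\gap(S)\geq g_*$ and any $T\subset S$,
\[
\Big|\frac{Y_T}{Y_{T_1}Y_{T_2}}-1\Big|\leq Ce^{-c\gap(S)}\leq\frac12\quad\text{on }V'.
\]
For such $S$ and real $h$ we have
\[
W_S=\sum_{T\subset S}(-1)^{|S\setminus T|}\ln\frac{Y_T}{Y_{T_1}Y_{T_2}}.
\]
With the principal logarithm, this formula extends $W_S$ to a holomorphic function on $V'$ of size $O(e^{-c\gap(S)})$. So the sum of $W_S$ over all these sets is holomorphic on $V'$.

Only finitely many sets $S\in\cS_m$ have $\gap(S)<g_*$. For each of them the terms $\ln Y_T$ with $T\subsetneq S$ extend holomorphically to $V'$, by (\ref{Lower}). It now follows from Lemma \ref{CoefLem} that on $V'\cap\bbR$,
\[
g_m'(h)=\sum_{S\in\cS_m,\ \gap(S)<g_*}\frac{Y_S'(h)}{Y_S(h)}+\psi(h),
\]
where $\psi$ is holomorphic on $V'$. The right hand side is meromorphic on $V'$. Its residue at $\zeta$ is the sum of the orders of vanishing at $\zeta$ of the functions $Y_S$ in the sum. This is a positive integer, because $S_*$ is one of the sets. By the identity theorem $g_m$ has no holomorphic extension to $V'$, and hence none to $V$. \qed

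\subsection{Completing the proof of Theorem \ref{SingThm}}
(i) Take $\rho=\del_b$. By Lemma \ref{PropLem} and Proposition \ref{NoDisc}, the compact set $\{t\in[0,1]:\mu_t\in\cC(I,M)\}$ is polar for every $I$ and $M$. The union of these sets is polar, and (\ref{Main}) holds for all $t\in(0,1)$ outside it.

(ii) For $s,t\in[0,1]$ put $\rho_s=s\del_b+(1-s)\rho$ and $\mu_{t,s}=(1-t)\del_a+t\rho_s$. The coefficient of $t^m$ in the corresponding $A_n$ is a polynomial in $s$ of degree at most $m$. Hence the same is true for $g_m(\rho_s,h)$.

Fix $I$ and $M$, and suppose that $\{t:\mu_{t,s}\in\cC(I,M)\}$ is not polar for uncountably many $s$. By Lemma \ref{PropLem} there are $j\in\bbN$ and infinitely many values of $s$ for which all the functions $g_m(\rho_s,\cdot)|_I$ extend to the $1/j$-neighborhood of $I$. By Lagrange interpolation in $s$, all the functions $g_m(\rho_1,\cdot)|_I$ extend to this neighborhood as well. Since $\rho_1=\del_b$, this contradicts Proposition \ref{NoDisc}. By Fubini's theorem the closed set $\{(t,s):\mu_{t,s}\in\cC(I,M)\}$ therefore has Lebesgue measure zero. The substitution $p=1-t$, $q=ts$ gives (ii).

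(iii) The densities whose laws belong to $\cC(I,M)$ form a closed set in $L^1$. Suppose that this set has an interior point $\rho$ relative to the space of probability densities. Then there is $\ve>0$ so that it contains $p\rho_1+q\rho_2+(1-p-q)\rho$ for all probability densities $\rho_1,\rho_2$ on $[b,a]$ and all $p,q\in(0,\ve)$. Let $\rho_1\to\del_a$ and $\rho_2\to\del_b$ weakly. Since $\cC(I,M)$ is weakly closed, it contains $p\del_a+q\del_b+(1-p-q)\rho$ for all $p,q\in(0,\ve)$. No law in $\cC(I,M)$ satisfies (\ref{Main}), so this contradicts (ii). Each of these closed sets is thus nowhere dense, and (iii) follows. \qed

\section{Examples}\label{ExSec}

Assumption \ref{KAss} holds with $\alpha=\frac12$ when $K(n)$ is the probability that the simple random walk on $\bbZ$ first returns to the origin at time $2n$. It also covers the Poland-Scheraga model with any loop exponent $1+\alpha>1$. The examples below apply to all these choices of $K$.

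\subsection{Charges with analytic densities}
Suppose that $\mu$ has a density $\psi$ which extends holomorphically to a strip $|\Im z|<\del$, with
\[
\sup_{|y|<\del}\int(1+|x|)|\psi(x+iy)|\,dx<\infty.
\]
The map $z\to\psi(x-z)dx$ from the strip to $\cM$ is locally bounded, and its integrals against continuous functions with compact support are holomorphic. These functionals determine the norm of $\cM$, so the map is holomorphic. By Theorem \ref{AnThm} (ii), $F(\mu,\cdot)$ is real analytic on $(h_c(\mu),\infty)$. This applies to the logistic law, to the logarithm of a gamma variable, and to Student laws with more than one degree of freedom.

\subsection{Charges with finitely many values}
Fix values $b=y_1<\dots<y_k=a$, where $k\geq2$. Then (\ref{Main}) holds for Lebesgue almost every probability vector on these values. For $k=2$ this follows from Theorem \ref{SingThm} (i). For $k\geq3$ it follows from Theorem \ref{SingThm} (ii) and Fubini's theorem, with $\rho$ supported on $\{y_2,\dots,y_{k-1}\}$.

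Now add to each of these charges an independent centered Gaussian variable with variance $\beta^2>0$. This changes the free energy by at most $\beta$, uniformly in $h$. However small $\beta$ is, Theorem \ref{AnThm} (iii) shows that the new free energy has no singularity in its localized phase.

\end{document}
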